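\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[capitalize,nameinlink]{cleveref}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\seq}{\subseteq}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ceil}[1]{{\lceil#1\rceil}}
\newcommand{\floor}[1]{{\lfloor#1\rfloor}}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Claim,sibling=theorem]{claim}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\crefname{claim}{Claim}{Claims}

\title{Beyond Cell Sampling for Every Word Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Siegel's cell sampling argument gives an explicit problem with $n$ inputs and $m$ queries for which $t$ adaptive probes require space $s\geq\widetilde{\Omega}\left(n\cdot(\frac{m}{n})^{1/t}\right)$. The known improvements either forbid adaptivity or lose a factor exponential in the word size. We prove that $s\geq\widetilde{\Omega}\left(n\cdot(\frac{m}{n})^{1/(t-1)}\right)$ for adaptive data structures, for every word size and every $t\geq2$. In particular, two adaptive probes require space $\widetilde{\Omega}(m)$.

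For even $t$ and a field of size $q$, we also prove that $s\geq\widetilde{\Omega}\left(n\cdot(\frac{m}{n})^{2/t}/q^{1-2/t}\right)$. Both bounds use only the limited independence of the answers. Under this assumption, the larger of the two is optimal up to logarithmic factors whenever $t$ is even or the word size is at least $\log(m)$.
\end{abstract}

\section{Introduction}
Let $\F$ be a finite field of size $q$, and let $f\colon\F^n\times[m]\to\F$ be a problem with $n$ inputs and $m$ queries. A \emph{static data structure} for $f$ with space $s$ and query time $t$ encodes each input $x\in\F^n$ as a memory $z\in\F^s$, and recovers any requested value $f(x,i)$ from at most $t$ cells of $z$. Computation is free. The data structure is \emph{adaptive} if the address of a probe may depend on the values read before it. The quantity $w=\log(q)$ is the \emph{word size}. We let $q$ grow with $n$, since the usual choice in the cell probe model is $w=\Theta(\log(m))$.

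One can always tabulate the answers ($s=m$, $t=1$) or store the input ($s=n$, $t=n$), and for most problems nothing much better is possible~\cite{Milt93}. Much less is known for \emph{explicit} problems, those computable in polynomial time. The standard hard examples are the \emph{$k$-wise independent} problems, in which the answers to any $k\leq m$ distinct queries on a uniform input are uniform in $\F^k$. There are explicit ones with $k=\widetilde{\Omega}(n)$, and for them the cell sampling technique of Siegel~\cite{Siegel04} (see also~\cite{PTW10,Lar12}) gives
\[
s\geq\widetilde{\Omega}\left(n\cdot\left(\frac{m}{n}\right)^{1/t}\right)\,.
\]

This bound has been improved in two settings.
\begin{itemize}
\item For \emph{non-adaptive} data structures, Golovnev, Gur, and Shinkar~\cite{GGS23} raised the exponent to $1/(t-1)$ over every field. For $t=2$ they obtained $s\geq m-\widetilde{O}(m/n)$.
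\item For \emph{short words}, Korten, Pitassi, and Impagliazzo~\cite{KPI25} proved the adaptive lower bound $s\geq\widetilde{\Omega}\left(n\cdot(\frac{m}{n})^{2/t}\cdot2^{-O(w)}\right)$ for even $t$. Guruswami, Lyu, and Yuan~\cite{GLY25} extended it to odd~$t$. These results apply to one-bit answers. Both papers give slightly larger exponents for $w=1$, the best being $2/(t-1)$ for non-adaptive probes~\cite{GLY25}.
\end{itemize}
The factor $2^{-O(w)}$ cancels the gain once $q$ is a large enough power of $m/n$. To our knowledge, Siegel's bound has therefore remained the best one for adaptive data structures with such words, even for $t=2$, where it gives $s\geq\widetilde{\Omega}(\sqrt{mn})$.

\paragraph{Our results.}
We obtain the exponent $1/(t-1)$ with no restriction on adaptivity or on the word size. For even $t$, we also replace the factor $2^{-O(w)}$ by $2^{-(1-2/t)w}$. Our bounds extend to data structures with \emph{bounded error}, by which we mean that a uniform query on a uniform input is answered correctly with probability at least $2/3$. By averaging, this covers randomized data structures.

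\begin{restatable}{theorem}{mainthmds}\label{thm:main_ds}
Let $\F$ be a finite field of any size $q=q(n)$, let $n\leq m\leq\poly(n)$, and put $L=\ceil{\log_q(m)}\cdot\log(m)$. There is an explicit problem with $n$ inputs and $m$ queries for which every adaptive bounded-error data structure with space $s$ and query time $t\geq2$ satisfies the following.
\begin{enumerate}
\item For every $t$,
\[
s\geq\Omega\left(n\cdot\left(\frac{m}{n}\right)^{1/(t-1)}\cdot\frac{1}{L}\right)\,.
\]
\item For every even $t$,
\[
s\geq\Omega\left(n\cdot\left(\frac{m}{n}\right)^{2/t}\cdot\frac{1}{q^{1-2/t}\cdot L}\right)\,.
\]
\item If $t=2$ and $q\geq m^{150}$, then $s\geq\Omega(m)$. If, moreover, $\log(q)=\omega(\log(m))$ and the data structure makes no errors, then $s\geq m-o(m)$.
\end{enumerate}
The constants hidden in $\Omega(\cdot)$ do not depend on $t$ or $q$.
\end{restatable}

For $q\geq m$, the problem is to evaluate a polynomial of degree less than $n$ at one of $m$ points, and $L=\log(m)$. The first two items are the cases $h=1$ and $h=t/2$ of the following general bound.

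\begin{restatable}{theorem}{mainthm}\label{thm:main_indep}
There is an absolute constant $c>0$ with the following property. Let $t\geq2$ and $k\geq400t\log(m)$. Suppose that a $k$-wise independent problem with $m$ queries over a field of size $q$ has an adaptive bounded-error data structure with space $s$ and query time $t$. Then for every integer $1\leq h\leq t/2$,
\[
s\geq\frac{c\cdot k}{\log(m)}\cdot\left(\frac{m}{k\cdot q^{h-1}}\right)^{1/(t-h)}\,.
\]
\end{restatable}

\paragraph{Comparison to earlier techniques.}
Ordinary cell sampling disposes of all but the last $2h$ probes, so the task is to analyze decision trees of depth $2h$. Two non-adaptive probes define a fixed graph on the cells. The argument of~\cite{GGS23} finds a small subgraph with more edges than vertices, and the corresponding answers cannot be independent. With adaptive probes the subgraph depends on the input, and there is no fixed set of queries to which independence can be applied. For very large fields we overcome this by duplicating cells, after which a union bound over all possible subgraphs becomes affordable.

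For the remaining fields we use a spectral argument. It builds on the Kikuchi matrices of~\cite{WAM19,GKM22}, the row pruning of~\cite{GKM22}, an operator version of the reweighting in~\cite{HKM23}, and the observation of~\cite{KPI25} that the trace method needs only limited independence. The proofs in~\cite{KPI25,GLY25} pass from decision trees to Boolean XOR instances, at a cost exponential in $w$. We instead build the matrix directly from the paths of the trees. This works because a memory agrees with the \emph{last} $h$ probes of only $q^h$ paths, just as it does with the first $h$ probes, however adaptive the tree is. For sparse linear equations, which correspond to non-adaptive linear query algorithms, the same dependence on $q$ was obtained by Kocurek and Manohar~\cite{KM25} for both parities of~$t$.

The next proposition limits what independence alone can give. Its proof is a first moment calculation for sparse matrices, in the spirit of~\cite{Siegel04,LPS97,GGS23,LPP23}.

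\begin{proposition}\label{prop:upper}
Let $t\geq2$ and $2\leq k\leq m$. Over every field of size $q$ there is a $k$-wise independent problem with $k(\ceil{\log_q(m)}+1)$ inputs and $m$ queries that has an errorless non-adaptive data structure with query time $t$ and space $O(tk\Phi)$, where
\[
\Phi=\max\left\{\left(\frac{m}{k}\right)^{1/(t-1)},\ \left(\frac{m}{k}\right)^{2/t}\cdot\frac{1}{q^{1-2/t}}\right\}\,.
\]
\end{proposition}
\begin{proof}
Let $b=\ceil{200k\Phi}$ and $u=q-1$. Consider a matrix $H$ with $m$ rows and $t$ blocks of $b$ columns. Independently for each row and block, put a uniform non-zero field element in a uniform position. We show that with positive probability every $k$ rows are linearly independent.

A minimal dependent set of $j\leq k$ rows has $j\geq2$, and it satisfies a linear relation with no zero coefficients. Up to scaling, there are $u^{j-1}$ such relations. Suppose that the rows touch $v_a$ columns of block $a$, and let $v=\sum_av_a$. The rows have rank $j-1$, and no column is touched exactly once, so $j-1\leq v\leq tj/2$. For a fixed set of rows, relation, and tuple $(v_a)$, the probability of this event is at most
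\[
\prod_{a=1}^t\binom{b}{v_a}\left(\frac{v_a}{b}\right)^ju^{-v_a}\leq e^v\left(\frac{j}{b}\right)^{tj-v}u^{-v}\,.
\]
There are at most $2^{tj}$ tuples, and $e^v\leq2^{tj}$. The expression $(j/b)^{tj-v}u^{j-1-v}$ is largest at $v=j-1$ or at $v=tj/2$. Hence a minimal dependent set of size $j$ exists with probability at most
\[
\left(4^t\cdot\frac{em}{j}\cdot\max\left\{\left(\frac{j}{b}\right)^{t-1},\ \left(\frac{j}{b}\right)^{t/2}u^{1-t/2}\right\}\right)^j\,.
\]
The base of this power is non-decreasing in $j$, and at $j=k$ it is at most $e\cdot4^t\cdot(2/200)^{t/2}<1/2$. The sum over $j\geq2$ is thus less than one.

Fix a good $H$, let $n=k(\ceil{\log_q(m)}+1)$, and choose $G\in\F^{tb\times n}$ uniformly. Any $k$ rows of $HG$ are dependent with probability less than $q^{k-n}\leq m^{-k}$. So for some $G$ the problem $f(x,i)=(HGx)_i$ is $k$-wise independent. The data structure stores $z=Gx$.
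\end{proof}

For $k\geq400t\log(m)$, \cref{thm:main_indep,prop:upper} determine the least space of a $k$-wise independent problem up to a factor of $O(t\log(m))$ in two cases: for even $t$ over every field, and for every $t$ when $q\geq(m/k)^{1/(t-1)}$. In these cases, adaptivity and errors together save at most this factor.

For odd $t$ and smaller fields the two bounds do not match, and we leave the exact dependence on $q$ open. We also note that for fields of constant size we do not improve on~\cite{KPI25,GLY25}, and that for two non-adaptive probes the bound of~\cite{GGS23} is sharper than ours.

\section{Preliminaries}
Logarithms are binary unless a base is shown, and $\|\cdot\|$ denotes the Euclidean norm of a vector or the spectral norm of a matrix. We write $y_i=f(x,i)$ for the answers on a uniform input $x$.

A \emph{literal} is a pair consisting of a cell and a value in $\F$. A set of literals is \emph{consistent} if its cells are distinct. We identify a memory $z\in\F^s$ with the consistent set of its $s$ literals. The algorithm for query $i$ is a $q$-ary decision tree $T_i$ whose leaves are labeled by elements of $\F$. A \emph{path} always runs from the root to a leaf. We view it as a sequence of literals, and give it the label of its leaf. In a tree of depth $t\leq s$, we assume that every path probes exactly $t$ distinct cells. This can be arranged by skipping repeated probes and adding dummy ones.

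We use two results of Golovnev, Gur, and Shinkar.
\begin{lemma}[{\cite[Lemmas~5 and~6]{GGS23}}]\label{lem:ggs}
Let $G$ be a multigraph on $s\geq2$ vertices.
\begin{enumerate}
\item If $G$ has at least $(1+\eps)s$ edges, where $\eps>0$, then some set $S$ of at most $8\ceil{1/\eps}\log(s)$ vertices spans at least $|S|+1$ edges.
\item If $G$ has at least $2s+g+1$ edges, where $g\geq1$ is an integer, then some set $S$ of at most $8g\log(s)$ vertices spans at least $|S|+g$ edges.
\end{enumerate}
\end{lemma}

\begin{claim}\label{claim:fano}
A bounded-error data structure for a $k$-wise independent problem has space $s\geq k/13$.
\end{claim}
\begin{proof}
The $k$ queries with the smallest error probabilities have average error at most $1/3$. Let $H_2$ be the binary entropy function. By Fano's inequality and concavity, the entropy of their answers given the memory is at most $k\left(H_2(1/3)+\frac13\log(q-1)\right)\leq0.92k\log(q)$. Therefore $k\log(q)\leq s\log(q)+0.92k\log(q)$.
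\end{proof}

The matrix Bernstein inequality~\cite[Theorem~1.4]{Tropp12} states that if $Y_i$ are independent symmetric $N\times N$ matrices with $\E Y_i=0$, $\|Y_i\|\leq R$, and $\|\sum_i\E Y_i^2\|\leq\sigma^2$, then for all $u\geq0$,
\begin{equation}\label{eq:bernstein}
\Pr\left[\Big\|\sum_iY_i\Big\|\geq u\right]\leq2N\exp\left(-\frac{u^2}{2\sigma^2+2Ru/3}\right)\,.
\end{equation}
We need a version for limited independence in which the variance is measured only on the vectors of interest.

\begin{claim}\label{claim:bernstein}
Let $r\geq\log(N)$ be a positive even integer, and let $b,d>0$. Let $X_i$ be finitely many $r$-wise independent real $N\times N$ matrices with $\E X_i=0$ and $\|X_i\|\leq b$. With probability at least $1-2^{-r}$, we have
\[
\Big|\sum_i\phi^\top X_i\phi\Big|\leq50\left(\sqrt{rd}+rb\right)
\]
simultaneously for all unit vectors $\phi$ such that $\sum_i\E\|X_i\phi\|^2\leq d$ and $\sum_i\E\|X_i^\top\phi\|^2\leq d$.
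\end{claim}
\begin{proof}
Replacing $X_i$ by $(X_i+X_i^\top)/2$, we may assume that the matrices are symmetric. Let
\[
\Sigma=\sum_i\E X_i^2\,,\qquad\Gamma=dI+\Sigma\,,\qquad Y_i=\Gamma^{-1/2}X_i\Gamma^{-1/2}\,,\qquad Y=\sum_iY_i\,.
\]
Since $\Gamma^{-1}\preceq I/d$, we have $\|Y_i\|\leq b/d$ and $\sum_i\E Y_i^2\preceq\Gamma^{-1/2}\Sigma\Gamma^{-1/2}/d\preceq I/d$. Put $\mu=\sqrt{2r/d}+rb/d$.

Suppose first that the matrices are fully independent. Then \eqref{eq:bernstein} gives $\Pr[\|Y\|\geq\theta\mu]\leq2Ne^{-\theta r}$ for all $\theta\geq1$, and so
\[
\E\,\tr(Y^r)\leq N\mu^r\left(1+2N\int_0^\infty r\theta^{r-1}e^{-\theta r}\,d\theta\right)\leq3N^2\mu^r\leq(8\mu)^r\,.
\]
Each term in the expansion of $\tr(Y^r)$ involves at most $r$ of the matrices, so the same estimate holds under $r$-wise independence. As $r$ is even, $\|Y\|^r\leq\tr(Y^r)$. By Markov's inequality, $\|Y\|\leq16\mu$ with probability at least $1-2^{-r}$. In that event, every $\phi$ as in the statement satisfies $|\sum_i\phi^\top X_i\phi|\leq\|Y\|\cdot\phi^\top\Gamma\phi\leq32\mu d$, which gives the claim.
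\end{proof}

\section{Decision trees with independent answers}\label{sec:trees}
Throughout this section, $y_1,\dots,y_m$ are $k$-wise independent and uniform in $\F$, and $\ell\geq1$ is an integer such that
\begin{equation}\label{eq:params}
4\ell\leq s\leq m\qquad\text{and}\qquad200\ell\log(m)\leq k\,.
\end{equation}
Let $Q\seq[m]$, and let $(T_i)_{i\in Q}$ be a fixed family of decision trees over $s$ cells. We call the family \emph{viable} if, with probability at least $q^{-\ell}/m$ over $y$, there is a memory $z$ such that $T_i(z)=y_i$ for at least $3|Q|/5$ indices $i\in Q$. Our goal is to show that viable families are small.

We begin with trees of depth two over large fields. For an integer $\Delta\geq1$, such a family is \emph{$\Delta$-balanced} if each cell is probed by at most $\Delta$ roots and by at most $\Delta q$ children of roots. Any family can be made $\Delta$-balanced by duplicating cells. A cell probed by $a$ roots and $a'$ children needs at most $1+a/\Delta+a'/(\Delta q)$ copies, so the new number of cells is at most
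\begin{equation}\label{eq:balance}
s+2|Q|/\Delta\,.
\end{equation}
Every old memory yields a new one on which the trees give the same outputs.

For a memory $z$, define a multigraph $G(z,y)$ on the cells. For each $i\in Q$ with $T_i(z)=y_i$, it has an edge joining the two cells that $T_i$ probes on $z$.

\begin{lemma}\label{lem:witness}
Consider a $\Delta$-balanced family of trees of depth two over at most $m$ cells. Let $g\geq1$ be an integer and $1\leq v_0\leq k-g$. The probability that, for some memory $z$, some set $S$ of at most $v_0$ cells spans at least $|S|+g$ edges of $G(z,y)$ is at most
\[
m^{3g}\cdot(16\Delta)^{v_0}\cdot q^{-g}\,.
\]
\end{lemma}
\begin{proof}
Let $\mathcal{G}$ be the multigraph whose vertices are the literals and whose edges are all the paths of all the trees. It does not depend on $y$ or $z$. A literal comes first on at most $\Delta q$ paths and second on at most $\Delta q$ paths, so $\mathcal{G}$ has maximum degree at most $2\Delta q$.

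A \emph{witness} is a subgraph of $\mathcal{G}$ that has a consistent set of $v\leq v_0$ vertices, exactly $v+g$ edges, and at most $g$ components. A consistent set contains at most one path of each tree, so the edges of a witness come from distinct trees. The witness is \emph{correct} if each of its edges has label $y_i$, where $T_i$ is the tree it comes from. Since $v+g\leq k$, this happens with probability $q^{-v-g}$.

Suppose that $z$ and $S$ are as in the statement. Among the components of the subgraph induced on $S$, keep only those with more edges than vertices, and keep only $g$ of these if there are more. The number of edges still exceeds the number of vertices by at least $g$. Delete edges outside a spanning forest until the excess is exactly $g$. Attaching to each cell its value in $z$ now gives a correct witness.

It remains to count the witnesses with $v$ vertices. We first describe a spanning forest. There are at most $4^v$ shapes of rooted ordered forests. If the shape has $g'\leq g$ components, then there are at most $(mq)^{g'}$ choices for the roots and $(2\Delta q)^{v-g'}$ choices for the forest edges. Once the vertices are known, each of the remaining $g+g'\leq2g$ edges is determined by the index of its tree. So there are at most $m^{3g}(8\Delta q)^v$ witnesses with $v$ vertices. The probability that some witness is correct is therefore at most $\sum_{1\leq v\leq v_0}m^{3g}(8\Delta)^vq^{-g}\leq m^{3g}(16\Delta)^{v_0}q^{-g}$.
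\end{proof}

\begin{lemma}\label{lem:large}
If $q\geq m^{150}$, then every viable family of trees of depth two has $|Q|<10s$.
\end{lemma}
\begin{proof}
Suppose that $|Q|\geq10s$, and make the family $20$-balanced. By \eqref{eq:balance}, it now has $s'\leq|Q|/5$ cells. By viability, with probability at least $q^{-\ell}/m$ some graph $G(z,y)$ has at least $3|Q|/5\geq2s'+2\ell+1$ edges. By item~2 of \cref{lem:ggs}, the event in \cref{lem:witness} then occurs with $g=2\ell$ and $v_0=16\ell\log(m)$. But its probability is at most
\[
m^{6\ell}\cdot320^{16\ell\log(m)}\cdot q^{-2\ell}\leq m^{140\ell}q^{-2\ell}<q^{-\ell}/m\,.\qedhere
\]
\end{proof}

We turn to smaller fields, and to trees of any even depth $2h\leq\ell$. A \emph{sample} is a consistent set of $\ell$ literals. All matrices below are indexed by samples, so their dimension is $N\leq(sq)^\ell$. For a memory $z$, let $\phi_z$ be the unit vector that equals $\binom{s}{\ell}^{-1/2}$ on the samples contained in $z$ and is zero elsewhere. The fraction of these samples that contain $h$ given literals of $z$ is
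\[
p=\binom{s-h}{\ell-h}\Big/\binom{s}{\ell}\geq\left(\frac{\ell}{2s}\right)^h\,.
\]
For a path $\pi$, let $\pi^-$ and $\pi^+$ be the sets of its first $h$ and last $h$ literals. For $i\in Q$ and $a\in\F$, let $A_{i,a}(U,V)=1$ if $T_i$ has a path $\pi$ with label $a$ such that
\[
U\setminus V=\pi^-\qquad\text{and}\qquad V\setminus U=\pi^+\,,
\]
and let $A_{i,a}(U,V)=0$ otherwise. Put $A_i=\sum_aA_{i,a}$.

\begin{claim}\label{claim:kikuchi}
The following hold for every $i\in Q$ and every memory $z$.
\begin{enumerate}
\item The average row sum of $A_i$ over the rows $U\seq z$ is at most $pq^h$. The same is true for columns.
\item $\sum_a\|A_{i,a}\phi_z\|^2\leq pq^h$ and $\sum_a\|A_{i,a}^\top\phi_z\|^2\leq pq^h$.
\item The submatrix of $A_i$ indexed by the samples contained in $z$ has at most one non-zero entry in each row and column. Moreover, $\phi_z^\top A_{i,a}\phi_z$ equals $\rho$ if $a=T_i(z)$ and is zero otherwise, where
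\[
\rho=\binom{s-2h}{\ell-h}\Big/\binom{s}{\ell}\geq2^{-h}p\,.
\]
\end{enumerate}
\end{claim}
\begin{proof}
Let $W$ and $W'$ be consistent sets. All paths with $\pi^-\seq W$ pass through the same node at depth $h$. Through each of the $q^h$ nodes at depth $h$ passes at most one path with $\pi^+\seq W'$. Hence at most $q^h$ paths have $\pi^-\seq W$, at most $q^h$ paths have $\pi^+\seq W'$, and at most one path has both properties. In particular, $A_i$ is a $0/1$ matrix. Note also that a path contributes at most one entry to any row or column.

A path contributes to a row $U\seq z$ only if $\pi^-\seq U$. At most $q^h$ paths have $\pi^-\seq z$, and for each of them $\pi^-\seq U$ holds for a $p$ fraction of these rows. The same argument with $\pi^+$ applies to columns. This proves item~1.

Taking $W=U$ and $W'=z$, we see that \emph{every} row $U$ of $A_i$ has at most one non-zero entry in the columns $V\seq z$. Thus $\sum_a\|A_{i,a}\phi_z\|^2$ equals the number of ones in these columns divided by $\binom{s}{\ell}$, which is at most $pq^h$ by item~1. Taking $W=z$ and $W'=V$ gives the bound for the transposes. This proves item~2 and the first part of item~3.

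An entry with $U,V\seq z$ can come only from the path that $T_i$ follows on $z$. This path gives $\binom{s-2h}{\ell-h}$ such entries, one for each choice of $U\cap V$. Finally, $\rho/p=\prod_{j=0}^{h-1}\frac{s-\ell-j}{s-h-j}\geq2^{-h}$, since $\ell+h\leq s/2$.
\end{proof}

A single matrix $A_{i,a}$ may have norm as large as $q^h$, and this would cost a factor of $q$ in \cref{claim:bernstein}. To avoid the loss, we delete the rows and columns in which the label $a$ is overrepresented, and show that the labels $y_i$ are rarely affected.

\begin{lemma}\label{lem:small}
There is an absolute constant $C$ such that if $q<m^{150}$ and $2\leq2h\leq\ell$, then every viable family of trees of depth $2h$ satisfies
\[
|Q|\cdot\left(\frac{\ell}{2s}\right)^h\leq C\cdot4^hq^{h-1}k\,.
\]
\end{lemma}
\begin{proof}
Let $M=|Q|\cdot p$, and suppose for contradiction that $M>C\cdot4^hq^{h-1}k$, where $C$ is sufficiently large. Let $r=2\floor{k/2}$ and $K=160\cdot2^h$. By \eqref{eq:params}, we have $r\geq199\ell\log(m)$. Since $N\leq m^{151\ell}$, it follows that
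\begin{equation}\label{eq:r}
r\geq\log(N)\qquad\text{and}\qquad2\cdot2^{-r}<q^{-\ell}/m\,.
\end{equation}

Let $D_{i,a}$ be the diagonal $0/1$ matrix that marks a sample $U$ if row $U$ or column $U$ of $A_{i,a}$ has more than $Kq^{h-1}$ ones. Let
\[
B_{i,a}=(I-D_{i,a})A_{i,a}(I-D_{i,a})\,.
\]
All row and column sums of $B_{i,a}$ are at most $Kq^{h-1}$, so $\|B_{i,a}\|\leq Kq^{h-1}$. Write $\overline{D}_i$ and $\overline{B}_i$ for the averages of $D_{i,a}$ and $B_{i,a}$ over $a\in\F$. We apply \cref{claim:bernstein} twice.

First, take $X_i=D_{i,y_i}-\overline{D}_i$, which has norm at most one. A row or column of $A_i$ with sum $u$ causes a mark for at most $u/(Kq^{h-1})$ labels. By item~1 of \cref{claim:kikuchi}, every fixed memory $z$ satisfies
\[
\E\|X_i\phi_z\|^2\leq\phi_z^\top\overline{D}_i\phi_z\leq\frac{1}{q}\cdot\frac{2pq^h}{Kq^{h-1}}=\frac{2p}{K}\,.
\]
So with probability at least $1-2^{-r}$, all memories $z$ satisfy
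\begin{equation}\label{eq:marks}
\sum_{i\in Q}\phi_z^\top D_{i,y_i}\phi_z\leq\frac{2M}{K}+50\left(\sqrt{\frac{2rM}{K}}+r\right)\leq\frac{4M}{K}\,,
\end{equation}
where the last step uses the assumed lower bound on $M$.

Second, take $X_i=B_{i,y_i}-\overline{B}_i$, which has norm at most $2Kq^{h-1}$. Entrywise, $0\leq B_{i,a}\leq A_{i,a}$ and $\phi_z\geq0$. By item~2 of \cref{claim:kikuchi}, every fixed memory $z$ satisfies
\[
\E\|X_i\phi_z\|^2\leq\E\|B_{i,y_i}\phi_z\|^2\leq\frac1q\sum_a\|A_{i,a}\phi_z\|^2\leq pq^{h-1}\,,
\]
and likewise for $X_i^\top$. So with probability at least $1-2^{-r}$, all memories $z$ satisfy
\begin{equation}\label{eq:spectral}
\sum_{i\in Q}\phi_z^\top\left(B_{i,y_i}-\overline{B}_i\right)\phi_z\leq50\left(\sqrt{rMq^{h-1}}+2rKq^{h-1}\right)<\frac{M}{20\cdot2^h}\,,
\end{equation}
again by the lower bound on $M$.

By \eqref{eq:r} and viability, there is an outcome $y$ for which \eqref{eq:marks} and \eqref{eq:spectral} hold and some memory $z$ has $T_i(z)=y_i$ for at least $3|Q|/5$ indices. By item~3 of \cref{claim:kikuchi}, marking a sample $U\seq z$ deletes at most two ones from the submatrix indexed by the samples contained in $z$. Hence
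\[
\phi_z^\top B_{i,y_i}\phi_z\geq\phi_z^\top A_{i,y_i}\phi_z-2\phi_z^\top D_{i,y_i}\phi_z\,.
\]
The same item gives $\sum_i\phi_z^\top A_{i,y_i}\phi_z\geq3\rho|Q|/5$ and $\phi_z^\top\overline{B}_i\phi_z\leq\rho/q\leq\rho/2$. Together with \eqref{eq:marks}, this shows that the left-hand side of \eqref{eq:spectral} is at least
\[
\left(\frac35-\frac12\right)\rho|Q|-\frac{8M}{K}\geq\frac{M}{10\cdot2^h}-\frac{M}{20\cdot2^h}=\frac{M}{20\cdot2^h}\,,
\]
a contradiction.
\end{proof}

\section{Data structure lower bound}
We now use cell sampling to turn a data structure into a viable family of shallower trees.

\begin{lemma}\label{lem:sampling}
Suppose that a $k$-wise independent problem has a bounded-error data structure with space $s$ and query time $t$, and that $\ell\geq2t$ satisfies \eqref{eq:params}. Let $0\leq j<t$ and $\gamma=(\ell/(2s))^j$. If $\gamma m\geq30$, then there is a viable family of at least $\gamma m/30$ trees of depth $t-j$.
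\end{lemma}
\begin{proof}
Choose a uniform set $S$ of $\ell$ cells. For an input $x$, let $Q(x)$ be the set of queries whose first $j$ probes lie in $S$. Let $Z(x)$ be the number of correctly answered queries in $Q(x)$, minus $3|Q(x)|/5$. The probability over $S$ that $i\in Q(x)$ is the same for all $i$ and $x$, and it is at least $\gamma$. So we can fix $S$ such that
\[
\E_x[Z(x)]\geq\gamma m\left(\frac23-\frac35\right)=\frac{\gamma m}{15}\,.
\]
Since $Z(x)\leq m$, we have $Z(x)\geq\gamma m/30$ with probability at least $\gamma/30$. Hence, for some $\alpha\in\F^S$, the event that $Z(x)\geq\gamma m/30$ and the cells of $S$ contain $\alpha$ has probability at least $\gamma q^{-\ell}/30\geq q^{-\ell}/m$.

The contents $\alpha$ determine the set $Q=Q(x)$. For each $i\in Q$, they also determine the node of $T_i$ reached after $j$ probes. Take the subtrees rooted at these nodes. On the event above, at least $3|Q|/5$ of them output the correct answer, and $|Q|\geq Z(x)\geq\gamma m/30$.
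\end{proof}

\mainthm*
\begin{proof}
By \cref{claim:fano}, $s\geq k/13$. This proves the theorem when $m\leq kq^{h-1}$, and in particular when $q\geq m^{150}$ and $h\geq2$. The theorem is also immediate when $s>m$. In the remaining cases, let $\ell=\floor{k/(200\log(m))}$. Then $\ell\geq2t$, and \eqref{eq:params} holds. We claim that for an absolute constant $C'\geq150$,
\begin{equation}\label{eq:final}
m\cdot\left(\frac{\ell}{2s}\right)^{t-h}\leq C'\cdot4^hq^{h-1}k\,.
\end{equation}

Let $\gamma=(\ell/(2s))^{t-2h}$. If $\gamma m<30$, then \eqref{eq:final} is clear. Otherwise, \cref{lem:sampling} gives a viable family of at least $\gamma m/30$ trees of depth $2h$. For $q<m^{150}$, \eqref{eq:final} follows from \cref{lem:small}. For $q\geq m^{150}$ we have $h=1$, and \cref{lem:large} gives $\gamma m<300s$. The left-hand side of \eqref{eq:final} is then at most $150\ell$, so \eqref{eq:final} holds again.

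Since $1\leq h\leq t-h$, taking roots in \eqref{eq:final} yields
\[
s\geq\frac{\ell}{8C'}\cdot\left(\frac{m}{k\cdot q^{h-1}}\right)^{1/(t-h)}\,,
\]
and it remains to note that $\ell\geq k/(400\log(m))$.
\end{proof}

\mainthmds*
\begin{proof}
Let $\delta=\ceil{\log_q(m)}$, and let $\mathbb{K}$ be the extension of $\F$ of degree $\delta$, identified with $\F^\delta$. Fix distinct points $\xi_1,\dots,\xi_m\in\mathbb{K}$, and let $k=\floor{n/\delta}$. For large $n$ we have $n/(2\delta)\leq k\leq n$. Read the first $k\delta$ inputs as the coefficients of a polynomial $P$ of degree less than $k$ over $\mathbb{K}$, and let $f(x,i)$ be the first coordinate of $P(\xi_i)$. This problem is explicit, and by interpolation it is $k$-wise independent.

If $t>2\log(m)$, then $(m/n)^{1/(t-1)}\leq(m/n)^{2/t}\leq2$, and items~1 and~2 follow from \cref{claim:fano}. Otherwise $k\geq400t\log(m)$ for large $n$, and the two items follow from \cref{thm:main_indep} with $h=1$ and $h=t/2$.

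For item~3, assume that $s\leq m$, and let $\ell=\floor{k/(200\log(m))}$ as before. \Cref{lem:sampling} with $j=0$ and \cref{lem:large} give $s>m/300$.

Finally, suppose that $\log(q)=\omega(\log(m))$ and that the data structure makes no errors. Fix an integer $\Delta\geq4$, and suppose that $s\leq(1-3/\Delta)m$. Make the family of all $m$ trees $\Delta$-balanced. By \eqref{eq:balance}, it has $s'\leq(1-1/\Delta)m$ cells. For every input, with memory $z$ and answers $y$, the graph $G(z,y)$ has $m\geq(1+1/\Delta)s'$ edges. By item~1 of \cref{lem:ggs}, the event in \cref{lem:witness} with $g=1$ and $v_0=8\Delta\log(m)$ has probability one. Hence
\[
q\leq m^3\cdot(16\Delta)^{8\Delta\log(m)}\,,
\]
which fails for large $n$. Since $\Delta$ was an arbitrary constant, $s\geq m-o(m)$.
\end{proof}

\end{document}
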